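\documentclass[12pt,oneside]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\k{\boldsymbol{k}}
\def\m{\mathfrak{m}}
\def\cO{\mathcal{O}}
\def\cR{\mathcal{R}}
\def\cN{\mathcal{N}}
\def\cU{\mathcal{U}}
\def\st{\operatorname{st}}
\def\cl{\operatorname{cl}}
\def\an{\mathrm{an}}

\begin{document}

\title{An o-minimal field over which every closed almost complex
manifold is symplectic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct an o-minimal field over which the existence $h$-principle
for symplectic forms holds on closed manifolds: every nondegenerate
$2$-form is definably homotopic to a definable exact symplectic form.
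Over the same field the $3$-sphere has a flat metric, the $2$-torus has
a metric of constant curvature $1$, and every closed orientable manifold
of Euler characteristic zero has a nowhere vanishing closed $1$-form.
Each of these statements is false over $\R$. The field is defined by a
case distinction on the standard part, and the main step is a general
criterion for such a definition to give an o-minimal structure.
\end{abstract}

\section{Introduction}

By an {\em o-minimal field\/} we mean an o-minimal expansion of a real
closed field. A {\em closed manifold\/} is a compact connected Nash
submanifold of some $\R^N$, of positive dimension and without boundary.
By Nash's theorem, every such manifold in the smooth category is
diffeomorphic to one of these. If $M$ is a closed manifold and $R$ is an
o-minimal field containing $\R$, then the formula for $M$ defines a
manifold $M(R)$. On it we have definable $C^r$ forms and metrics, and the
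usual formulas give their exterior derivatives and curvatures.

\medskip\noindent
This paper is about two questions.
\begin{enumerate}
\item[(1)] Do the classical obstructions of global differential geometry,
such as those coming from the theorems of Stokes and Gauss--Bonnet, hold
over every o-minimal field?
\item[(2)] If not, which closed manifolds carry a given kind of geometric
structure over some o-minimal field?
\end{enumerate}
Their origin is a problem of van den Dries \cite{vdd} from 1996, discussed
also by Ma\v{r}\'{\i}kov\'{a} \cite{mar}: is every o-minimal field {\em
pseudo-real}, that is, does it satisfy the sentences true in all
expansions of the real field? Much of topology does transfer, for example
homotopy theory \cite{bo} and PL topology \cite{shiota}. Some analysis
transfers through the standard part map. Berarducci and Otero \cite{beo}
obtained a real valued measure on the definable sets that are bounded by
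an integer, and it is shown in \cite{mar}, under a first-order assumption
on the convex subring, that taking standard parts commutes almost
everywhere with differentiation.

In 2007 Hrushovski and Peterzil \cite{hp} answered van den Dries's question
negatively. In a field of Lipshitz and Robinson \cite{lr}, a divergent power
series gives a complex differentiable solution of $F=z^2F'+z$ near $0$.
Further examples are in \cite{clr}. These failures of transfer are local
and do not decide (1). We answer (1) negatively, and we answer (2) for
symplectic forms and, on orientable manifolds, for nonsingular closed
$1$-forms.

\medskip\noindent {\bf Geometry over an o-minimal field.\/}
We construct one o-minimal expansion $\cR$ of the Hahn field
$R=\R((t^{\R}))$ such that, for every finite $r\ge 2$:
\begin{enumerate}
\item[a)] every nondegenerate Nash $2$-form on a closed manifold $M$ is
definably homotopic, through nondegenerate forms on $M(R)$, to a definable
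exact symplectic form of class $C^r$ (Theorem \ref{sympl});
\item[b)] if $M$ is a closed orientable manifold of Euler characteristic
zero, then $M(R)$ has a nowhere vanishing definable closed $1$-form of
class $C^r$ (Theorem \ref{oneform});
\item[c)] $S^3(R)$ has a definable flat Riemannian metric of class $C^r$
(Theorem \ref{flat});
\item[d)] the $2$-torus has a definable $C^\infty$ Riemannian metric of
constant curvature $1$ (Theorem \ref{field}).
\end{enumerate}
The hypotheses in a) and b) are necessary over any o-minimal field
(Proposition \ref{necessary}). Consequently:
\begin{quote}
{\em A closed manifold has a definable symplectic form over some o-minimal
field containing $\R$ if and only if it is almost complex.}
\end{quote}
Over $\R$ no closed manifold has an exact symplectic form, $S^6$ is not
symplectic, and neither is the connected sum of three copies of
$\mathbb{CP}^2$ \cite{taubes}. The last two are symplectic over $\cR$. A real
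closed manifold with a form as in b) fibres over the circle
\cite{tischler}, and c) and d) contradict the theorems of Cartan--Hadamard
and Gauss--Bonnet. So none of these real theorems can be proved by an
argument valid in all o-minimal fields.

\medskip\noindent {\bf Gluing.\/}
Let $u$ be a generic real analytic map on a torus. We define a function $F$
by applying one of finitely many semialgebraic differential operators to
$u$ at $x$, the choice depending on $\st x$. Theorem \ref{gluing} says that
$(R,F)$ is o-minimal, provided that passing from one operator to an adjacent
one amounts to an infinitesimal change of $u$. For the proof we note that
$(R,F)$ is weakly o-minimal, and that it is o-minimal unless it defines the
valuation ring. We then build two elementary extensions, one from each of
two different convex subrings, and an isomorphism between them that does not
carry the one ring to the other.

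From this we get a closed $1$-form on an annulus which is zero near one
boundary circle and is the angle form near the other. Statements a), b) and
c) follow from this one form by real differential topology.

\medskip\noindent {\bf Remark.\/}
Our notion of a generic map is modelled on the strongly transcendental
functions of Le Gal \cite{legal}, who proved that a generic restricted smooth
function generates an o-minimal structure on $\R$. Expressing transcendence
through differentials and derivations is the method of Ax \cite{ax}; see also
Kirby \cite{kirby}. Reducing an $h$-principle on a closed manifold to the
filling of standard holes is the scheme of Thurston \cite{thurston} and of
Borman, Eliashberg and Murphy \cite{bem}. The real result closest to a) is the
$h$-principle of Eliashberg and Murphy \cite{emu} for symplectic cobordisms
with an overtwisted end and for symplectic forms with a conical singularity.
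The metric in c) is suggested by Berger's collapse of $S^3$ along the Hopf
fibres.

\medskip\noindent {\bf Preliminaries.\/}
``Definable'' allows parameters. Let $T_{\an}$ be the theory of the real field
with restricted analytic functions. We use the following results.
\begin{enumerate}
\item[(i)] $T_{\an}$ is o-minimal and model complete. If $\Gamma$ is a
divisible ordered abelian group, then the Hahn field $\R((\Gamma))$, with
analytic functions given by Taylor expansion, is a model of $T_{\an}$
\cite{dmm}.
\item[(ii)] The convex hull of an elementary substructure of a model of
$T_{\an}$ is a $T_{\an}$-convex subring. The theory of models of $T_{\an}$
with a proper $T_{\an}$-convex subring is model complete and weakly o-minimal
\cite{dl}.
\item[(iii)] Let $X,Y$ be semialgebraic sets over an o-minimal field, with $X$
closed and bounded. The natural map from semialgebraic to definable homotopy
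classes of continuous maps $X\to Y$ is bijective \cite[Theorem 3.1]{bo}.
\end{enumerate}
We use without comment that semialgebraic $C^r$ cut-off functions exist, that
$C^r$ maps between Nash manifolds have Nash approximations on compact sets,
and that a continuous definable function on a closed and bounded set attains
its extrema. Real semialgebraic maps are extended to larger fields without
change of notation. A {\em step\/} on a compact real interval is a function
equal to $0$ near the left endpoint and to $1$ near the right endpoint.

For $L\models T_{\an}$, let $\T^n(L)$ be the group of points of $L^n$ that are
bounded by an integer, modulo $\Z^n$. We identify it with
$[0,1)^n\subseteq L^n$ and use translations as charts. Put $\T^n:=\T^n(\R)$.
Real analytic maps on $\T^n$ extend to $\T^n(L)$.

\section{Gluing along the standard part map}

We work with the fields
$$R:=\R((t^{\R})),\qquad \k:=\R((s^{\Q})),\qquad K:=\k((t^{\R})),$$
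where $s$ and $t$ are positive infinitesimals and $t<\k^{>0}$. By (i) they are
models of $T_{\an}$, and $R$ and $\k$ are elementary substructures of $K$. Let
$v\colon K^{\times}\to\R$ be the $t$-adic valuation; $R$ and $K$ are complete
for $v$.

Let $\cO$ be the convex hull of $\R$ in $R$, with standard part map
$\st\colon\cO\to\R$. Let $V_1$ and $V_2$ be the convex hulls of $\R$ and of
$\k$ in $K$, with maximal ideals $\m_1,\m_2$ and standard part maps
$\st_1\colon V_1\to\R$ and $\st_2\colon V_2\to\k$. Then $V_1\ne V_2$ and
$V_1\cap R=V_2\cap R=\cO$. So by (ii),
\begin{equation}\label{elem}
(R,\cO)\preceq (K,V_1)\quad\text{and}\quad (R,\cO)\preceq (K,V_2)
\end{equation}
as expansions of models of $T_{\an}$.

\subsection{Generic maps and derivations}

Let $u\colon\T^n\to\R^m$ be analytic. Let $U_l$ be the set of
$x=(x_1,\dots,x_l)\in(\R^n)^l$ whose entries have distinct images in $\T^n$.
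For given $l$ and $r$, define $J=J_u$ on $U_l$ by
$$J(x):=\big(x,(\partial^\alpha u(x_i))_{i\le l,\,|\alpha|\le r}\big).$$

\begin{definition}\label{generic}
The map $u$ is {\em generic\/} if the following holds for all $l,r$ and every
tuple $P=(P_1,\dots,P_c)$ of polynomials over $\Q$ on the target of $J$. If
$x\in U_l\cap[0,1]^{nl}$, $P(J(x))=0$, and $dP$ has rank $c$ at $J(x)$, then
$d(P\circ J)$ has rank $c$ at $x$.
\end{definition}

\noindent
Each instance of this condition is a first-order sentence, so it passes to all
models of $T_{\an}$.

\begin{lemma}\label{exist}
There are generic maps of arbitrarily small $C^1$-norm.
\end{lemma}
\begin{proof}
Let $\mathfrak B$ be the Banach space of maps $\T^n\to\R^m$ whose Fourier
coefficients satisfy $\sum_\nu|a_\nu|e^{|\nu|}<\infty$. These maps are analytic,
and the norm dominates each $C^r$-norm. Fix $l,r,P$ and an integer $N>0$. Let
$G$ be the set of $u\in\mathfrak B$ for which the condition holds at those $x$
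whose entries have mutual distances at least $1/N$ in $\T^n$ and for which some
$c\times c$ minor of $dP(J(x))$ has absolute value at least $1/N$. By
compactness, $G$ is open.

By Hermite interpolation there is a finite dimensional space $E$ of
trigonometric polynomial maps that realizes all $r$-jets at any $l$ distinct
points of $\T^n$. Thus $(x,p)\mapsto J_{u+p}(x)$ is a submersion on
$U_l\times E$. By Sard's theorem, for almost all $p\in E$ the map $J_{u+p}$ is
transverse to the manifold $\{P=0,\ \operatorname{rank}dP=c\}$, and then
$u+p\in G$. So $G$ is dense. There are countably many sets $G$, and Baire's
theorem applies.
\end{proof}

In the rest of this section $u=(u_1,\dots,u_m)$ is generic. For
$L\models T_{\an}$ let $\Omega_{L/\Q}$ be the $L$-vector space of K\"ahler
differentials. For $q\in\T^n(L)$ put
$$\eta_{q,\alpha,\nu}:=d\big(\partial^\alpha u_\nu(q)\big)
-\sum_{i=1}^n\partial_i\partial^\alpha u_\nu(q)\,dq_i\ \in\ \Omega_{L/\Q}.$$
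We regard derivations of $L$ as linear functionals on $\Omega_{L/\Q}$.

\begin{lemma}\label{indep}
The elements $\eta_{q,\alpha,\nu}$ are linearly independent over $L$.
\end{lemma}
\begin{proof}
Consider a linear relation that involves the distinct points
$q=(q^1,\dots,q^l)$ and derivatives of order at most $r$. Put $z:=J(q)$. The
linear relations among the differentials of the coordinates of $z$ are spanned
by the covectors $dP(z)$, with $P$ a polynomial over $\Q$ vanishing at $z$.
Choose such $P=(P_1,\dots,P_c)$ for which the rows of $dP(z)$ are a basis of
these relations.

The given relation is a covector $\xi=\mu\cdot dP(z)$ with $\mu\in L^c$. By the
definition of the $\eta_{q,\alpha,\nu}$ we have $\xi\cdot dJ(q)=0$, that is,
$\mu\cdot d(P\circ J)(q)=0$. Genericity gives $\mu=0$, so $\xi=0$. The
coefficients of the given relation are among the entries of $\xi$.
\end{proof}

\begin{lemma}\label{deriv}
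Let elements $c_{q,\alpha,\nu}\in\k$ be given for all $q\in\T^n(\k)$ and all
$\alpha,\nu$, with $c_{q,\alpha,\nu}=0$ for $q\in\T^n$. Then there is a
derivation $D$ of $\k$ which vanishes on $\R$ and satisfies
$D(\eta_{q,\alpha,\nu})=c_{q,\alpha,\nu}$ for all $q,\alpha,\nu$.
\end{lemma}
\begin{proof}
Extend the family of the $\eta_{p,\alpha,\nu}$ with $p\in\T^n$ to a basis of
$\Omega_{\R/\Q}$ by elements $\zeta_b$. Let $D_b$ be the derivation of $\R$
that is $1$ on $\zeta_b$ and $0$ on the rest of this basis. Extend $D_b$
coefficientwise to $\k$; the extension is continuous for the $s$-adic topology.

Write $q\in\T^n(\k)$ as $p+h$ with $p$ real and $h$ infinitesimal, and let
$f=\partial^\alpha u_\nu$. Applying $D_b$ to
$f(q)=\sum_\beta\partial^\beta f(p)h^\beta/\beta!$ gives
$$D_b(f(q))=\sum_\beta\big(\nabla\partial^\beta f(p)\cdot D_bp\big)
\frac{h^\beta}{\beta!}+\nabla f(q)\cdot D_bh=\nabla f(q)\cdot D_bq .$$
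So $D_b$ annihilates all $\eta_{q,\alpha,\nu}$. Together with Lemma \ref{indep}
this shows that the $\eta_{q,\alpha,\nu}$ and the images of the $\zeta_b$ are
jointly linearly independent in $\Omega_{\k/\Q}$. Take a functional with the
prescribed values on the former and the value $0$ on the latter. It vanishes on
the image of $\Omega_{\R/\Q}$.
\end{proof}

\subsection{Automorphisms}

Each point of $\T^n(K)$ is uniquely $q+h$ with $q\in\T^n(\k)$ and
$h\in\m_2^n$. A {\em formal map\/} $f\colon\T^n(K)\to K^m$ is a map given by
series $f_q\in\k[[t,Y]]^m$, one for each $q\in\T^n(\k)$, through
$f(q+h)=f_q(t,h)$. Here $Y=(Y_1,\dots,Y_n)$, and the series converge for $v$.
No relation between different $f_q$ is required. By Taylor's formula $u$ is a
formal map, with $u_q=\sum_\alpha\partial^\alpha u(q)Y^\alpha/\alpha!$.

\begin{proposition}\label{homog}
Let $f$ be a formal map with $f_q\equiv u_q \pmod t$ for all $q\in\T^n(\k)$,
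and $f_q=u_q$ for all $q\in\T^n$. Then $K$ has an ordered field automorphism
$\sigma$ which fixes $R$ pointwise, such that $\sigma\circ u=f\circ\sigma$ and
$v(\sigma a-a)\ge v(a)+1$ for all $a\in K^\times$.
\end{proposition}
\begin{proof}
We construct formal maps $f^1=u,f^2,\dots$ with $f^j_q\equiv f_q\pmod{t^j}$ for
all $q$, and $f^j_q=u_q$ for real $q$. Given $f^j$, write
$$f_q-f^j_q\equiv t^j\sum_\alpha c_{q,\alpha}\frac{Y^\alpha}{\alpha!}
\pmod{t^{j+1}},\qquad c_{q,\alpha}=(c_{q,\alpha,\nu})_\nu\in\k^m .$$
Then $c_{q,\alpha}=0$ for real $q$. Take $D$ as in Lemma \ref{deriv} and extend
it coefficientwise to $K$. The series $\sigma_j:=\exp(t^jD)$ defines an
automorphism of $K$ that fixes $R$, preserves $\k[[t]]$, and satisfies
$v(\sigma_ja-a)\ge v(a)+j$.

Put $f^{j+1}:=\sigma_j\circ f^j\circ\sigma_j^{-1}$. Since
$\sigma_j^{-1}(q+h)=q+\sigma_j^{-1}(h+q-\sigma_jq)$, this map is formal, with
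$$f^{j+1}_q(t,Y)=(\sigma_jf^j_q)(t,\,Y+q-\sigma_jq),$$
where $\sigma_j$ acts on the coefficients of $f^j_q$. For real $q$ this is
$u_q$. For any $q$ we have $f^j_q\equiv u_q\pmod t$, so modulo $t^{j+1}$,
$$f^{j+1}_q\equiv f^j_q+t^j\Big(Du_q-\sum_iDq_i\,
\frac{\partial u_q}{\partial Y_i}\Big)
=f^j_q+t^j\sum_\alpha c_{q,\alpha}\frac{Y^\alpha}{\alpha!}\equiv f_q .$$
This completes the construction.

The automorphisms $\tau_j:=\sigma_j\cdots\sigma_1$ preserve $v$. They converge
pointwise, and so do their inverses. The limit $\sigma$ is therefore an
automorphism; it fixes $R$ and satisfies the stated inequality. It preserves
the order because $K$ is real closed. Finally,
$\tau_j\circ u=f^{j+1}\circ\tau_j$, the map $f^{j+1}-f$ takes values in
$(t^{j+1}V_2)^m$, and $f$ is continuous. Hence $\sigma\circ u=f\circ\sigma$.
\end{proof}

\subsection{O-minimality}

Let $S_1,\dots,S_N$ be a partition of $\T^n$ into real semialgebraic sets. Fix
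$r$, and let $\Phi_1,\dots,\Phi_N$ be maps, semialgebraic over $R$, which assign
a tuple in $R^e$ to a point of $\T^n(R)$ and an $r$-jet at that point. For a map
$w$ we write
$$\Phi_i[w](x):=\Phi_i\big(x,(\partial^\alpha w(x))_{|\alpha|\le r}\big).$$
We consider the following condition.
\begin{enumerate}
\item[($\mathcal G$)] Whenever $i\ne j$ and $p\in\cl(S_i)\cap S_j$, there is a
real analytic map $w(x,\epsilon)$ from a neighbourhood of $(p,0)$ in
$\T^n\times\R$ to $\R^m$ such that $w(x,0)=u(x)$ and
$$\Phi_i[w(\cdot,t)](x)=\Phi_j[u](x)\quad\text{for all $x\in\T^n(R)$ with
$\st x=p$.}$$
\end{enumerate}

\begin{theorem}\label{gluing} {\bf (Gluing Theorem)}
Assume $(\mathcal G)$. Define $F\colon\T^n(R)\to R^e$ by
$$F(x):=\Phi_i[u](x)\quad\text{if }\st x\in S_i .$$
Then the expansion $(R,F)$ of the ordered field $R$ is o-minimal.
\end{theorem}
\begin{proof}
For a real polynomial $P$ and $x\in[0,1]^n$, we have $P(\st x)>0$ if and only if
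$P(x)$ is positive and not infinitesimal. So $F$ is definable in $(R,\cO)$, and
$(R,F)$ is weakly o-minimal by (ii). Suppose that it is not o-minimal.

\smallskip\noindent{\em Claim 1.} $\cO$ is definable in $(R,F)$.

\smallskip\noindent
There is a definable, nonempty, downward closed set $C\subseteq R$ that is
bounded above and has no supremum. The definable set $G:=\{h:\ C+h=C\}$ is a
proper convex subgroup of $R$. If $G=\{0\}$, then there are $a_j\in C$ with
$a_j+t^j\notin C$ for $j=1,2,\dots$. These form a Cauchy sequence whose limit is
a supremum of $C$. So $G\ne\{0\}$. As the value group is $\R$, we have
$G=\{h:\ v(h)\ge c\}$ or $G=\{h:\ v(h)>c\}$ for some real $c$. In both cases
$\cO=\{a:\ aG\subseteq G\}$, which proves Claim 1.

\smallskip
Let $F_1$ and $F_2$ be the maps defined in $(K,V_1)$ and $(K,V_2)$ by the formula
that defines $F$ in $(R,\cO)$. Thus
$$F_1(x)=\Phi_j[u](x)\text{ if }\st_1x\in S_j,\qquad
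F_2(x)=\Phi_i[u](x)\text{ if }\st_2x\in S_i(\k).$$

\noindent{\em Claim 2.} There is an isomorphism
$\sigma\colon(K,F_2)\to(K,F_1)$ over $R$ with $\sigma(V_2)=V_2$.

\smallskip\noindent
Let $q\in\T^n(\k)$ and $p:=\st_1q$, say $q\in S_i(\k)$ and $p\in S_j$. Then
$p\in\cl(S_i)$. Define $f$ on $q+\m_2^n$ by $f:=u$ if $i=j$, and by
$f:=w(\cdot,t)$ if $i\ne j$, with $w$ as in $(\mathcal G)$. In the second case
$f_q$ is the Taylor series of $w$ at $(q,0)$. So $f$ is a formal map with
$f_q\equiv u_q\pmod t$. If $q$ is real, then $i=j$ and $f_q=u_q$. By
(\ref{elem}) the identity in $(\mathcal G)$ holds for all $x\in\T^n(K)$ with
$\st_1x=p$. Therefore
$$F_1(x)=\Phi_i[f](x)\quad\text{whenever }\st_2x\in S_i(\k).$$
Take $\sigma$ from Proposition \ref{homog}. It preserves $V_2$ and $\st_2$, and
it fixes the parameters of the $\Phi_i$. Derivatives are defined by limits in
the ordered field $K$, so
$\sigma\circ\partial^\alpha u=\partial^\alpha f\circ\sigma$. If
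$\st_2x\in S_i(\k)$, we get
$\sigma(F_2(x))=\Phi_i[f](\sigma x)=F_1(\sigma x)$. This proves Claim 2.

\smallskip
Let $\phi$ be a formula with parameters in $R$ that defines $\cO$ in $(R,F)$. By
(\ref{elem}), $\phi$ defines $V_1$ in $(K,F_1)$ and $V_2$ in $(K,F_2)$. Hence
$V_1=\sigma(V_2)=V_2$, a contradiction.
\end{proof}

\section{The field $\cR$}

\subsection{Construction}

\begin{theorem}\label{field}
The ordered field $R$ has an o-minimal expansion $\cR$ that defines
\begin{enumerate}
\item[$(1)$] a $C^\infty$ Riemannian metric of constant curvature $1$ on
$\T^2(R)$;
\item[$(2)$] for each $r\ge1$, a closed $C^r$ $1$-form $\vartheta$ on
$\T^1(R)\times R$, with coordinates $(x,y)$, such that $\vartheta=0$ for
$y\le0$ and $\vartheta=dx$ for $y\ge1$.
\end{enumerate}
\end{theorem}
\begin{proof}
Take a generic $u=(u_0,\bar u)\colon\T^2\to\R\times\R^2$ for which $d\bar u$ has
operator norm less than $1/2$. Let $S_1,\dots,S_4$ be the half-open squares of
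side $1/2$ that partition $[0,1)^2$. Let
$\ell_i=(\ell_i^1,\ell_i^2)\colon\T^2(R)\to R^2$ be the lift with values in the
half-open unit square concentric with $S_i$. It is a chart near $\cl(S_i)$.
Consider the disjoint closed bands
$$I_0:=\{(x,y):\ 0\le y\le 1/4\},\qquad I_1:=\{(x,y):\ 1/2\le y\le 3/4\}$$
in the torus, and the metric
$g_\epsilon:=(1+\epsilon|\xi|^2/4)^{-2}|d\xi|^2$ on the plane, which has
constant curvature $\epsilon$. Put
$$\Phi_i[u]:=\Big(du_0,\ \ \mathbf 1_{I_0}\cdot u_0,\ \
\mathbf 1_{I_1}\cdot(u_0+t\ell_i^1),\ \ (\ell_i+\bar u)^*g_t\Big),$$
where forms and metrics stand for their coefficients and $d\ell_i$ is read as
the identity. This is semialgebraic in the point and the $1$-jet of $u$.

We check $(\mathcal G)$ at $p\in\cl(S_i)\cap S_j$. Near $p$ the difference
$\ell_j-\ell_i$ is a constant $a=(a_1,a_2)\in\Z^2$. Put $w_0:=u_0+\epsilon a_1$
if $p\in I_1$, and $w_0:=u_0$ otherwise. This takes care of the first three
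entries.

Let $g'_\epsilon$ be the pullback of $g_\epsilon$ under translation by $a$, and
put $\xi_0:=\ell_i(p)+\bar u(p)$. Let $\exp_\epsilon$ and $\exp'_\epsilon$ be the
exponential maps of $g_\epsilon$ and $g'_\epsilon$ at $\xi_0$. Let
$c_\epsilon>0$ be the scalar with
$c_\epsilon^2g_\epsilon(\xi_0)=g'_\epsilon(\xi_0)$. The two metrics have the same
constant curvature, so
$\psi_\epsilon:=\exp_\epsilon\circ\,c_\epsilon\circ(\exp'_\epsilon)^{-1}$
satisfies $\psi_\epsilon^*g_\epsilon=g'_\epsilon$. This map is analytic in
$(\xi,\epsilon)$ near $(\xi_0,0)$, and $\psi_0$ is the identity. Put
$\bar w:=\psi_\epsilon(\ell_i+\bar u)-\ell_i$. Then
$$(\ell_i+\bar w)^*g_\epsilon=(\ell_j+\bar u)^*g_\epsilon$$
is an identity of real analytic functions near $(p,0)$. So it holds for
$\epsilon=t$, and $w=(w_0,\bar w)$ is as required.

Let $F=(\gamma,h_0,h_1,g)$ be given by Theorem \ref{gluing}, and put
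$\cR:=(R,F)$. Each fibre of $\st$ is open, and on it $F$ equals a single
$\Phi_i[u]$. So $g$ is a $C^\infty$ Riemannian metric of curvature $t$, and $tg$
has curvature $1$. For the same reason $\gamma$ is a closed $C^\infty$ form, and
$h_0,h_1$ are $C^\infty$ on the interiors of $I_0,I_1$ respectively, with
$dh_0=\gamma$ and $dh_1=\gamma+t\,dx$ there.

On the band $1/8\le y\le 5/8$ take semialgebraic $C^{r+1}$ functions
$\chi_0(y),\chi_1(y)$. Let $\chi_0$ be $1$ near $1/8$ and $0$ for $y\ge1/5$, and
let $\chi_1$ be $0$ for $y\le 3/5$ and $1$ near $5/8$. The form
$$t^{-1}\big(d(\chi_0h_0+\chi_1h_1)-\gamma\big)$$
is closed and $C^r$. It equals $0$ near $y=1/8$ and $dx$ near $y=5/8$. Extend it
by $0$ and $dx$, and change $y$ affinely, to obtain $\vartheta$.
\end{proof}

\noindent
The form $\vartheta$ has infinitely large coefficients, so it does not induce a
form over the residue field.

\medskip\noindent
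{\bf From here on ``definable'' refers to $\cR$, except in Proposition
\ref{necessary} and Section 6.}

\subsection{Cutting off closed forms}

Let $N$ be a closed manifold or a real rectangle. Let $\rho\colon N\to\R$ be
semialgebraic and $C^{r+1}$, and let $\theta$ be a semialgebraic $C^{r+1}$ map
from an open set containing $\{\rho\ge0\}$ to $\T^1$. We define
$$[\theta;\rho]:=(\theta,\rho)^*\vartheta,$$
extended by zero over $\{\rho<0\}$. This is a definable closed $C^r$ form on
$N(R)$. It equals $d\theta$ where $\rho\ge1$, and it vanishes where $\rho\le0$.

\begin{lemma}\label{rectangle}
Let $B$ and $\chi$ be semialgebraic $C^{r+1}$ steps on the two sides of a real
rectangle $Q$. Then there is a definable closed $C^r$ $1$-form on $Q(R)$ which
equals $\chi(y)\,dB(x)$ on a real neighbourhood of $\partial Q$.
\end{lemma}
\begin{proof}
We may assume $Q=[-1,1]^2$. Take $0<b<b'<1$ such that $B(x)\in\{0,1\}$ for
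$|x|\ge b$. On the complement of the slit $[-b,b]\times\{0\}$, define
$\theta:=B(x)\bmod\Z$ for $y>0$ and $\theta:=0$ for $y\le0$. This map is
$C^{r+1}$, and $d\theta=\chi\,dB$ near $\partial Q$. For large real $C$ the
function $\rho:=C(x^2+y^2-b'^2)$ is negative on the slit and exceeds $1$ on
$\partial Q$. Take $[\theta;\rho]$.
\end{proof}

The obstructions that come from homotopy theory remain in force.

\begin{proposition}\label{necessary}
Let $M$ be a closed manifold and $R'$ an o-minimal field containing $\R$. If
$M(R')$ has a continuous definable nondegenerate $2$-form, then $M$ is almost
complex. If it has a continuous definable nowhere vanishing $1$-form, then $M$
has Euler characteristic zero.
\end{proposition}
\begin{proof}
Let $\pi\colon E\to M$ be the bundle of nondegenerate $2$-forms, or of nonzero
covectors. It is semialgebraic. By (iii), a continuous definable section over
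$R'$ is definably homotopic to a semialgebraic map $f$, and $\pi\circ f$ is
semialgebraically homotopic to the identity. By Tarski's principle such a map
and homotopy exist over $\R$. Lifting the homotopy gives a continuous section of
$\pi$. In the first case this yields an almost complex structure, and in the
second the Poincar\'e--Hopf theorem applies.
\end{proof}

\section{Symplectic forms}

In the first two subsections everything is real and smooth. Homotopies of
nondegenerate forms are through nondegenerate forms. We use Gromov's theorem
\cite{gromov}, \cite[Theorem 10.2.2]{emi}: {\em on a manifold without compact
components, the inclusion of the space of exact symplectic forms into the space
of nondegenerate $2$-forms is a weak homotopy equivalence.}

\subsection{Boxes and bridges}

Write the points of $\R^{2n}$ as $(z,x,y)$ with $z\in\R^{2n-2}$. Let
$\omega_0:=\omega_1+dy\wedge dx$, where $\omega_1$ is the standard symplectic
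form in $z$. For a function $A$ of $z$ and a $1$-form $\beta$ in $x,y$ we have
$(dA\wedge\beta)^2=0$ and $\omega_0^{n-1}\wedge dA\wedge\beta=0$. Hence
\begin{equation}\label{harmless}
(\omega_0+dA\wedge\beta)^n=\omega_0^n .
\end{equation}
This identity holds over $R$ as well, however large $\beta$ may be.

\begin{definition}
A {\em box\/} for a closed $2$-form $\Omega$ on a $2n$-manifold is an embedded
copy of $\Delta\times Q$, with $\Delta\subseteq\R^{2n-2}$ a closed ball and $Q$
a closed rectangle, on which
$$\Omega=\omega_0+d\big(A(z)\chi(y)\,dB(x)\big),$$
where $A$ vanishes near $\partial\Delta$ and $B,\chi$ are steps. A {\em boxed
form\/} is a closed $2$-form together with finitely many disjoint boxes outside
of which it is nondegenerate.
\end{definition}

For a boxed form $\Omega$, let $\Omega^\natural$ be obtained by deleting in each
box the term $A\chi'\,dy\wedge dB$. This term is supported in the interior of the
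box. So $\Omega^\natural$ is smooth, and it is nondegenerate by (\ref{harmless}).

Now let $n\ge2$ and $\Sigma:=S^{2n-1}$, and let $y$ be the last coordinate on
$\Sigma\times\R$. The pullback of a form $\Omega$ under $y\mapsto y+a$ is
denoted by $\Omega^a$. Let $\cN$ be the set of continuous nondegenerate $2$-forms
on the bundle $T\Sigma\oplus\R$ over $\Sigma$, an open subset of a Banach space.
A nondegenerate form $\Omega$ on $\Sigma\times[a,b]$ gives a path
$y\mapsto\Omega(y)$ in $\cN$. Homotopies of paths keep the endpoints fixed.

Let $\Omega',\Omega''$ be symplectic forms on $\Sigma\times\R$. A {\em bridge\/}
from $\Omega'$ to $\Omega''$ is a boxed form $\Xi$ on some $\Sigma\times[a,b]$,
with boxes in the interior, such that $\Xi^a=\Omega'$ and $\Xi^b=\Omega''$ near
$\Sigma\times\{0\}$. Its {\em path\/} is $y\mapsto\Xi^\natural(y)$. Bridges can
be concatenated. The next lemma says that boxes allow us to move backwards.

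\begin{lemma}\label{back}
Let $\Omega$ be an exact symplectic form on $\Sigma\times\R$ and $\cU$ a
neighbourhood of $\Omega(0)$ in $\cN$. For all small $\delta>0$ there is a bridge
from $\Omega^\delta$ to $\Omega^{-\delta}$ whose path is homotopic to a path in
$\cU$.
\end{lemma}
\begin{proof}
Write $\Omega=d\lambda$, and define the vector field $X$ by
$\iota_X\Omega=-dy$. It is nowhere zero and tangent to the spheres
$\Sigma\times\{y\}$, and for every $1$-form $\beta$,
\begin{equation}\label{contract}
n\,dy\wedge\beta\wedge\Omega^{n-1}=\beta(X)\,\Omega^n .
\end{equation}
By Darboux's theorem with one coordinate prescribed, every point has a chart
$(z,x,y)$ in which $y$ is the given function, $\Omega=\omega_0$, and
$X=\partial/\partial x$.

\smallskip\noindent{\em Claim.} There are finitely many disjoint discs
$\Delta_j\times\{x_j\}\times\{0\}$, each lying in such a chart, whose interiors
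together meet every orbit of $X$ in $\Sigma\times\{0\}$.

\smallskip\noindent
Cover $\Sigma\times\{0\}$ by finitely many compact sets
$\Delta\times[-a,a]\times\{0\}$ lying in charts, and treat them one at a time.
For $z\in\Delta$, the segment over $z$ is transverse to the discs already
chosen, so it meets them in a finite set. Hence a small disc around some point of
the segment misses them. The projections of the interiors of finitely many such
discs cover $\Delta$. Move these discs slightly so that their $x$-coordinates are
distinct. This proves the Claim.

\smallskip
Thicken the discs to disjoint sets $\Delta_j\times I_j\times[-b,b]$, with $I_j$ a
compact interval. Take nondecreasing steps $B_j$ on $I_j$. Take functions
$A_j\ge0$ on $\Delta_j$ that vanish near $\partial\Delta_j$, such that the sets
$\{A_j>0\}\times\{x_j\}\times\{0\}$ still meet every orbit in
$\Sigma\times\{0\}$. This is possible by compactness. Put
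$$\gamma:=\sum_jA_j\,dB_j,\qquad \varphi:=\gamma(X)\ge0$$
on $\Sigma\times[-b,b]$, and let $X_\tau$ be the flow of $X$. By compactness
there is $T>0$ with $\int_0^T\varphi\circ X_\tau\,d\tau>0$ on
$\Sigma\times\{0\}$. For
$g:=T^{-1}\int_0^T(T-\tau)\,\varphi\circ X_\tau\,d\tau$, integration by parts
gives
$$(\gamma+dg)(X)=\frac1T\int_0^T\varphi\circ X_\tau\,d\tau .$$
After decreasing $b$, this is positive on $\Sigma\times[-b,b]$.

The form $\lambda^{-5\delta}-\lambda$ is $O(\delta)$ in the $C^1$-norm on
$\Sigma\times[-b,b]$. After multiplying the $A_j$, and hence $\gamma$ and $g$, by
a large constant, we have for all small $\delta$:
$$\beta:=\delta(\gamma+dg)+\lambda^{-5\delta}-\lambda\quad\text{satisfies}\quad
\beta(X)\ge\delta,\quad \|\beta\|_{C^1}=O(\delta).$$
Let $\chi_1(y)$ and $\chi_2(y)$ be nondecreasing steps on $[3\delta/2,2\delta]$
and on $[2\delta,3\delta]$, extended by constants. On
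$\Sigma\times[\delta,4\delta]$ put
$$\Xi:=d\big(\lambda-\delta\chi_1\gamma+\chi_2\beta\big).$$
Then $\Xi=\Omega$ near $y=\delta$ and $\Xi=\Omega^{-5\delta}$ near $y=4\delta$.
The sets $\Delta_j\times I_j\times[3\delta/2,2\delta]$ are boxes for $\Xi$, with
$A=-\delta A_j$. For $0\le\tau\le1$ put
$$\Xi_\tau:=\Omega-\delta\chi_1\,d\gamma+\chi_2\,d\beta
+\tau\chi_2'\,dy\wedge\beta ,$$
so that $\Xi_1=\Xi^\natural$. By (\ref{contract}),
$$\Xi_\tau^n=\Big(1+O(\delta)+\tau\chi_2'\,\big(\beta(X)+O(\delta^2)\big)\Big)
\Omega^n ,$$
with constants that do not depend on $\chi_1,\chi_2,\tau$. So all $\Xi_\tau$ are
nondegenerate if $\delta$ is small. Thus $\Xi$ is a bridge from $\Omega^\delta$
to $\Omega^{-\delta}$. Its path is homotopic to that of $\Xi_0=\Omega+O(\delta)$,
which lies in $\cU$ for small $\delta$.
\end{proof}

\begin{lemma}\label{local}
Let $\Omega$ and $\cU$ be as in Lemma \ref{back}, with $\cU$ open. Any two exact
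symplectic forms $\Omega',\Omega''$ that are close enough to $\Omega$ in the
compact-open $C^\infty$ topology are joined by a bridge whose path is homotopic
to a path in $\cU$.
\end{lemma}
\begin{proof}
Fix $\delta$ as in Lemma \ref{back}, so small that $\Omega(y)\in\cU$ for
$|y|\le\delta$. On $\Sigma\times[-\delta,\delta]$ every closed $2$-form is exact.
By the open mapping theorem for Fr\'echet spaces we can write
$\Omega'-\Omega=d\mu'$ and $\Omega''-\Omega=d\mu''$ there, with $\mu',\mu''$
small in the $C^1$-norm. Fix steps $\chi_+$ on $[0,\delta]$ and $\chi_-$ on
$[-\delta,0]$. Then $\Omega+d((1-\chi_+)\mu')$ on $\Sigma\times[0,\delta]$ is a
bridge from $\Omega'$ to $\Omega^\delta$, and $\Omega+d(\chi_-\mu'')$ on
$\Sigma\times[-\delta,0]$ is a bridge from $\Omega^{-\delta}$ to $\Omega''$. They
have no boxes, and their paths lie in $\cU$. Put the bridge of Lemma \ref{back}
between them.
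\end{proof}

\subsection{Boxed forms on closed manifolds}

\begin{proposition}\label{boxed}
Let $\omega$ be a nondegenerate $2$-form on a closed $2n$-manifold $M$. Then
there is an exact boxed form $\Omega$ on $M$ with $\Omega^\natural$ homotopic to
$\omega$.
\end{proposition}
\begin{proof}
If $n=1$, take a Darboux rectangle for $\omega$ and put
$\Omega:=\omega+A\chi'\,dy\wedge dB$, with the constant $A$ chosen so that
$\int_M\Omega=0$.

Let $n\ge2$. Take a chart $\R^{2n}\subseteq M$ centred at a point $p$. On this
chart $\omega$ is homotopic to a constant form $\Omega_0$. By Gromov's theorem,
on $M\setminus\{p\}$ it is homotopic to an exact symplectic form $\Omega_1$.
Identify $\R^{2n}\setminus\{0\}$ with $\Sigma\times\R$, the unit sphere being
$\Sigma\times\{0\}$. On this set the two homotopies give a path of nondegenerate
forms from $\Omega_0$ through $\omega$ to $\Omega_1$. By Gromov's theorem again,
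this path is homotopic to a path $(\Omega_\tau)_{0\le\tau\le1}$ of exact
symplectic forms.

Apply Lemma \ref{local} to each $\Omega_\tau$ and a convex open neighbourhood of
$\Omega_\tau(0)$. By compactness there are $0=\tau_0<\dots<\tau_l=1$ and bridges
from $\Omega_{\tau_i}$ to $\Omega_{\tau_{i+1}}$ whose paths are homotopic to the
paths $\tau\mapsto\Omega_\tau(0)$ on $[\tau_i,\tau_{i+1}]$. Concatenate them to a
bridge $\Xi$ from $\Omega_0$ to $\Omega_1$, defined on $\Sigma\times[a,b]$.

Cut $M$ along the unit sphere and insert $\Sigma\times[a,b]$. The forms
$\Omega_0$ on the unit ball, $\Xi$ on the collar, and $\Omega_1$ on the rest make
up a boxed form $\Omega$. The path of $\Xi$ is homotopic to the original path from
$\Omega_0(0)$ through $\omega(0)$ to $\Omega_1(0)$. Running the two original
homotopies backwards therefore deforms $\Omega^\natural$ to the form which is
$\omega$ on the two old pieces and is the constant path $\omega(0)$ on the collar.
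Identify the new manifold with $M$ by a diffeomorphism that shrinks the collar in
the $y$-direction. Then $\Omega^\natural$ is homotopic to $\omega$.

Finally, $\Omega$ is exact outside a ball. As $2n>2$, restriction to the
complement of a ball is injective on $H^2$. So $\Omega$ is exact.
\end{proof}

\subsection{Filling the boxes}

\begin{theorem}\label{sympl}
Let $\omega$ be a nondegenerate Nash $2$-form on a closed manifold $M$, and let
$r\ge1$. Then there is a definable $C^{r+1}$ $1$-form $\Lambda$ on $M(R)$ such
that $d\Lambda$ is nondegenerate and definably homotopic to $\omega$.
\end{theorem}
\begin{proof}
Take $\Omega=d\lambda$ as in Proposition \ref{boxed}. Replace the boxes by
slightly smaller ones $P_j=\Delta_j\times Q_j$, so that the formula for $\Omega$
holds near $P_j$. Approximate the charts of the $P_j$ by Nash charts. By isotopy
extension, the old and the new charts differ near the $P_j$ by a diffeomorphism
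of $M$ isotopic to the identity. So we may assume that the charts are Nash near
the $P_j$. By the Poincar\'e lemma, after adding an exact form to $\lambda$ we
have
$$\lambda=\lambda_0+A_j\chi_j\,dB_j$$
on disjoint neighbourhoods $U_j$ of the $P_j$, where $\lambda_0$ is a polynomial
primitive of $\omega_0$.

Take semialgebraic $C^{r+2}$ functions $\kappa_j$ that are supported in $U_j$ and
equal to $1$ near $P_j$. Take a Nash $1$-form $\lambda^\sharp$ that is $C^1$-close
to $\lambda$. Take semialgebraic $C^{r+2}$ functions
$\tilde A_j,\tilde\chi_j,\tilde B_j$ that are $C^2$-close to $A_j,\chi_j,B_j$, and
have the same constant values near and beyond the boundaries of the factors of
$P_j$. The semialgebraic $C^{r+1}$ form
$$\tilde\lambda:=\Big(1-\sum_j\kappa_j\Big)\lambda^\sharp
+\sum_j\kappa_j\big(\lambda_0+\tilde A_j\tilde\chi_j\,d\tilde B_j\big)$$
is $C^1$-close to $\lambda$. Let $\tilde\omega$ equal $d\tilde\lambda$ outside the
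$P_j$, and $\omega_0+d\tilde A_j\wedge\tilde\chi_j\,d\tilde B_j$ on $P_j$. This
form is continuous, semialgebraic and $C^0$-close to $\Omega^\natural$. So it is
nondegenerate and homotopic to $\omega$. The homotopy can be taken piecewise linear
through finitely many semialgebraic forms. By Tarski's principle these statements
remain true over $R$.

By Lemma \ref{rectangle} there is a definable closed $C^{r+1}$ form $\beta_j$ on
$Q_j(R)$ that equals $\tilde\chi_j\,d\tilde B_j$ near the boundary. Define
$$\Lambda:=\lambda_0+\tilde A_j\beta_j\ \text{ on }P_j(R),\qquad
\Lambda:=\tilde\lambda\ \text{ elsewhere}.$$
The two expressions agree near $\partial P_j$, so $\Lambda$ is of class $C^{r+1}$.
Outside the boxes, $d\Lambda=\tilde\omega$. On $P_j(R)$ we have
$d\Lambda=\omega_0+d\tilde A_j\wedge\beta_j$, because $\beta_j$ is closed. By
(\ref{harmless}), every form on the segment from $\tilde\omega$ to $d\Lambda$ is
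nondegenerate.
\end{proof}

\noindent
Every almost complex closed manifold has a nondegenerate Nash $2$-form. So Theorem
\ref{sympl} and Proposition \ref{necessary} give the equivalence stated in the
Introduction.

\section{Closed $1$-forms and flat metrics}

\subsection{Nowhere vanishing closed $1$-forms}

We need three results of real topology. A closed manifold of dimension at least $4$
and Euler characteristic zero has a Morse--Smale vector field $X$ without zeros
\cite{asimov}. Such an $X$ has finitely many closed orbits, and there is a smooth
function $f$, constant on each of them, with $df(X)>0$ off the closed orbits
\cite{meyer}. Every closed orientable $3$-manifold has an open book decomposition
\cite{alexander}.

\begin{lemma}\label{flow}
Let $M$ be a closed orientable manifold of Euler characteristic zero. There are a
smooth vector field $X$, an open set $U\subseteq M$, a smooth map
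$\theta\colon U\to\T^1$, and smooth functions $f_1,\dots,f_l$ on $M$, such that
\begin{enumerate}
\item[$(1)$] $d\theta(X)>0$ on $U$, and $df_j(X)>0$ on $\{0\le f_j\le1\}$;
\item[$(2)$] $U$ and the sets $\{0<f_j<1\}$ cover $M$.
\end{enumerate}
\end{lemma}
\begin{proof}
In dimensions $1$ and $2$ the manifold is a circle or a torus, and we take $U=M$.

In dimension at least $4$ take $X$ and $f$ as above. Let $U$ be a union of small
disjoint tubes around the closed orbits, and let $\theta$ be the projection of each
tube to its core. Given $p\notin U$, perturb $f$ near $p$ so that $f(p)$ is not one
of its values on the closed orbits. An increasing affine change of $f$ then gives
$f_p$ with $f_p(p)=1/2$ and $df_p(X)>0$ on $\{0\le f_p\le1\}$. Finitely many $f_p$
suffice.

In dimension $3$ take an open book. Let $\theta_1$ be its fibration of the
complement of the binding. On tubes around the binding, let $\theta_2$ be the
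longitude and $\varrho\in[0,1]$ the radius, with $\theta_1$ the angular coordinate.
A partition of unity gives $X$ with $d\theta_2(X)>0$ on $\{\varrho\le1/4\}$, with
$d\varrho(X)>0$ on $\{1/5\le\varrho\le3/5\}$, and with $d\theta_1(X)>0$ outside
$\{\varrho<1/2\}$. Let $U$ be the complement of $\{1/4\le\varrho\le1/2\}$, with
$\theta=\theta_2$ on its inner part and $\theta=\theta_1$ on its outer part. Let
$f_1$ be a nondecreasing function of $\varrho$, constant near the binding and outside
the tubes, with $\{0\le f_1\le1\}=\{1/5\le\varrho\le3/5\}$ and with positive
derivative there.
\end{proof}

\begin{theorem}\label{oneform}
If $M$ is a closed orientable manifold of Euler characteristic zero and $r\ge1$, then
$M(R)$ has a nowhere vanishing definable closed $C^r$ $1$-form.
\end{theorem}
\begin{proof}
Take $X,U,\theta,f_j$ as in Lemma \ref{flow}. Choose a smooth $\rho$ with
$\{\rho\ge0\}\subseteq U$ and with $\rho>1$ outside $\bigcup_j\{0<f_j<1\}$. These
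conditions persist under small $C^1$ perturbations. So, after shrinking $U$, we may
assume that all the data are semialgebraic and $C^{r+1}$. Let $h$ be a semialgebraic
$C^{r+1}$ function with $h'>0$ on $(0,1)$ and $h'=0$ elsewhere. For
$\delta\in R^{>0}$ the form
$$\alpha:=\sum_jd(h\circ f_j)+\delta\,[\theta;\rho]$$
is closed. The sum is nonnegative on $X$, so $\alpha(X)>0$ where $\rho\ge1$. On
$\{\rho\le1\}$ the value of the sum on $X$ is at least a positive real constant, and
$[\theta;\rho](X)$ is bounded by an element of $R$. Hence $\alpha(X)>0$ everywhere if
$\delta$ is small enough.
\end{proof}

\subsection{A flat $3$-sphere}

\begin{theorem}\label{flat}
For each $r\ge2$ there are definable closed $C^r$ $1$-forms
$\alpha_1,\alpha_2,\alpha_3$ on $S^3(R)$ that are linearly independent at every point.
The Riemannian metric $\alpha_1^2+\alpha_2^2+\alpha_3^2$ is flat.
\end{theorem}
\begin{proof}
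Put $h(\xi):=\max(|\xi|-1,0)^{r+2}$, and consider the rounded cube
$$C:=\{\xi\in\R^3:\ h(\xi_1)+h(\xi_2)+h(\xi_3)=1\}.$$
Radial projection is a semialgebraic $C^{r+1}$ diffeomorphism $S^2\to C$. Composing it
with the Hopf map gives a submersion $f=(f_1,f_2,f_3)\colon S^3\to C$. Let $X,Y,Z$ be
a polynomial frame on $S^3$ with $X$ tangent to the fibres.

The Hopf bundle is trivial over each open hemisphere. So there are semialgebraic
$C^{r+1}$ maps $\theta_i^\pm\colon\{\pm f_i>0\}\to\T^1$ with $d\theta_i^\pm(X)>0$. Put
$$\beta_i:=[\theta_i^+;\,2f_i-1]-[\theta_i^-;\,-2f_i-1].$$
Then $\beta_i=d\theta_i^+$ where $f_i\ge1$, and $\beta_i=-d\theta_i^-$ where
$f_i\le-1$. Also $h'(f_i)=0$ where $|f_i|\le1$, and at each point some $|f_i|$ exceeds
$1$. It follows that
$$\sum_ih'(f_i)\,\beta_i(X)>0\quad\text{on }S^3(R).$$
Put $\alpha_i:=df_i+\delta\beta_i$ with $\delta\in R^{>0}$. Since $df(X)=0$, we have
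$$(\alpha_1\wedge\alpha_2\wedge\alpha_3)(X,Y,Z)=\delta G_1+\delta^2G_2+\delta^3G_3,$$
where the $G_i$ are continuous, definable and independent of $\delta$, and
$$G_1=\big(\beta_i(X)\big)_i\cdot\big(df(Y)\times df(Z)\big).$$
The cross product is a nonzero multiple of the normal vector $(h'(f_i))_i$ of $C$. So
$G_1$ has no zeros, and $|G_1|$ has a positive minimum in $R$. As $G_2$ and $G_3$ are
bounded, the $\alpha_i$ are everywhere independent if $\delta$ is small enough.

The $\alpha_i$ form a closed orthonormal coframe for $\sum_i\alpha_i^2$. By Cartan's
structure equations the Levi-Civita connection forms vanish, and hence so does the
curvature.
\end{proof}

\section{Open problems}

\begin{enumerate}
\item Which closed manifolds have a definable flat metric over some o-minimal field?
The proof of Theorem \ref{flat} collapses circles, which suggests that in dimension $3$
these are the graph manifolds.
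\item The forms in Theorems \ref{sympl}, \ref{oneform} and \ref{flat} have any
prescribed finite order of differentiability. Can they be taken $C^\infty$, perhaps in
another o-minimal field?
\item Does Gromov's non-squeezing theorem hold for definable symplectic embeddings over
every o-minimal field?
\item Is every almost complex structure on a closed manifold homotopic, over some
o-minimal field, to a definable one with vanishing Nijenhuis tensor?
\end{enumerate}

\end{document}
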